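\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}[lemma]{Question}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\SO}{\mathrm{SO}}

\title[Surfaces that do not virtually embed]{Surfaces in hyperbolic four-manifolds \\ that do not virtually embed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed arithmetic hyperbolic 4-manifold contains a $\pi_1$-injective surface that is not homotopic to a locally flat embedding in any finite cover, and another one that becomes homotopic to a locally flat embedding but never to a smooth one.

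It follows that the smooth and the topological minimal genus differ in some closed hyperbolic 4-manifolds. We also find $\pi_1$-injective surfaces that are topologically isotopic, but not smoothly isotopic in any finite cover.
\end{abstract}

\maketitle

\section*{Introduction}

The subject of this paper is the question below. Surfaces are closed, connected and oriented unless we say otherwise. An \emph{elevation of degree $d$} of a map $f\colon S\to M$ is a lift $S'\to M'$ of $f$ to connected finite covers, where $S'\to S$ has degree $d$.

\begin{question} \label{main:q}
Let $f\colon S\to M$ be a $\pi_1$-injective map from a surface to a closed hyperbolic $n$-manifold, with $n\geqslant 3$. Is some elevation of $f$ homotopic to an embedding?
\end{question}

When this happens, $f$ is said to \emph{virtually embed}. In dimension four there are two versions of the notion, since the embedding may be required to be smooth or only locally flat.

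For $n\geqslant 5$ the answer is yes by general position. For $n=3$ it is again yes, by Agol's theorem on subgroup separability \cite{Ag} combined with \cite{Sc, FHS}. This leaves $n=4$. Here Gromov, Lawson and Thurston \cite{GLT} and Kuiper \cite{Ku} used polyhedral surfaces, some with knotted vertices, to construct hyperbolic manifolds of infinite volume. Martelli, Riolo and Slavich \cite{MRS1, MRS2} embedded surfaces with non-zero self-intersection, and plumbings of them, in closed arithmetic manifolds. To our knowledge Question \ref{main:q} had not been settled for $n=4$ in either category.

We show that the answer is no in both, and that the two versions are not equivalent. We call a $\pi_1$-injective surface \emph{quasi-Fuchsian} if its group is convex cocompact.

\begin{theorem} \label{embed:thm}
Every closed arithmetic hyperbolic four-manifold $M$ contains quasi-Fuchsian surfaces $f_1$ and $f_2$ such that:
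\begin{enumerate}
\item $f_1$ does not virtually embed, not even locally flatly;
\item $f_2$ virtually embeds locally flatly, but not smoothly.
\end{enumerate}
\end{theorem}

The groups of these surfaces are separable, so the mechanism that removes self-intersections in dimension three is available and does not suffice.

Gabai \cite{Ga} proved that in a 3-manifold the Thurston norm cannot be lowered by allowing singular surfaces. For a class $\alpha\in H_2(M;\ZZ)$ in a 4-manifold, let
$$g_{\rm sing}(\alpha)\leqslant g_{\rm top}(\alpha)\leqslant g_{\rm diff}(\alpha)$$
be the least genus of a surface that represents $\alpha$ by a continuous map, a locally flat embedding, and a smooth embedding. Both inequalities can be strict in a closed hyperbolic manifold.

\begin{theorem} \label{genus:thm}
Every closed arithmetic hyperbolic four-manifold has an orientable finite cover with a class $\alpha_1$ such that $g_{\rm sing}(\alpha_1)<g_{\rm top}(\alpha_1)$, and one with a class $\alpha_2$ such that
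$$g_{\rm sing}(\alpha_2)=g_{\rm top}(\alpha_2)<g_{\rm diff}(\alpha_2).$$
\end{theorem}

The two categories also differ with regard to uniqueness.

\begin{theorem} \label{exotic:thm}
Every closed arithmetic hyperbolic four-manifold has a finite cover $M'$ containing two smoothly embedded quasi-Fuchsian surfaces $S$ and $S'$ that are related by a topological ambient isotopy, but are not smoothly isotopic. In every finite cover of $M'$, the same holds for any two components of their preimages that are related by the lifted isotopy.
\end{theorem}

All the surfaces come from one construction. We cut some totally geodesic surfaces into pieces with right-angled corners, and reassemble the pieces following a grid diagram of a knot. The result has four vertices, all knotted in the same way. As in \cite{MRS1, MRS2}, we control a neighbourhood of the surface and then embed it in a closed manifold. The knots that we feed into the construction, and their properties, are due to Freedman \cite{FQ}, Rudolph \cite{Ru}, and Hayden \cite{Ha}. Section \ref{proof:sec} contains the proofs, and Section \ref{comments:sec} some remarks and questions.

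\section{Surfaces with knotted vertices} \label{proof:sec}

\subsection{Traces}
Let $F$ be the compact oriented surface of genus $g$ with one boundary component. To attach a \emph{genus-$g$ handle} to a 4-manifold $Z$ along a framed knot in $\partial Z$ is to glue $F\times D^2$ to $Z$, identifying $\partial F\times D^2$ with a tubular neighbourhood of the knot via the framing. When $Z=B^4$ and the knot $J$ has framing $e$, we get the \emph{trace} $X_{g,e}(J)$.

Let $\Sigma$ be an embedded polyhedral surface of genus $g$ in an oriented 4-manifold, with $\Sigma\cdot\Sigma=e$. The links of its vertices are oriented knots $J_1,\ldots,J_r\subset S^3$. It is a standard fact that a smooth regular neighbourhood of $\Sigma$ is diffeomorphic to $X_{g,e}(J_1\#\cdots\# J_r)$, compare \cite{FM}. The ball is a neighbourhood of an arc in $\Sigma$ through all the vertices, and outside of it one rounds the edges of $\Sigma$ and takes a normal disc bundle.

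We write $K^r$ for the knot $K$ with reversed orientation. Our main tool is the following.

\begin{proposition} \label{main:prop}
Let $M$ be a closed arithmetic hyperbolic four-manifold and $K\subset S^3$ a knot. There is an even integer $e\neq 0$ with this property. For arbitrarily large $g$, there are a convex cocompact orientation-preserving subgroup $H<\pi_1(M)$ and an embedded polyhedral surface $\Sigma\subset N=\HH^4/H$ of genus $g$ such that:
\begin{itemize}
\item[(a)] the inclusion $\Sigma\hookrightarrow N$ is a homotopy equivalence;
\item[(b)] $\Sigma\cdot\Sigma=e$, and $\Sigma$ has four vertices, with links $K, K, K^r, K^r$;
\item[(c)] for every $\varepsilon>0$, every compact subset of $N$ is carried into the $2\varepsilon$-neighbourhood of $\Sigma$ by a smooth ambient isotopy that fixes the $\varepsilon$-neighbourhood pointwise.
\end{itemize}
\end{proposition}

The proof takes the next three subsections.

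\subsection{Grids}
In even dimensions all arithmetic lattices come from quadratic forms, see \cite{VS}. After passing to a finite cover we therefore have $M=\HH^4/\Gamma$, where $\Gamma$ is an orientation-preserving subgroup of finite index in $\SO(q,\mathcal O_k)$. Here $k$ is a totally real number field, and $q$ is a form over $k$ of signature $(4,1)$ whose other conjugates are definite. The form is anisotropic over $k$ because $M$ is closed. We use the hyperboloid model $\HH^4\subset\RR^{4,1}$.

For a $k$-rational subspace $U\subset\RR^{4,1}$ that meets $\HH^4$, let $\Gamma_U<\Gamma$ consist of the elements that fix $U^\perp$ pointwise. This is an arithmetic subgroup of the anisotropic group $\SO(q|_U)$, so it acts cocompactly on $U\cap \HH^4$, see \cite{BHC}. It preserves the orientation of $U\cap\HH^4$.

Fix a point $o\in\HH^4$ that spans a $k$-rational line, and an orthogonal splitting $T_o\HH^4=\Pi\oplus\Pi'$ into oriented $k$-rational planes. Let $S^3\subset T_o\HH^4$ be the unit sphere. A \emph{grid} consists of distinct unit vectors $u_1,\ldots,u_m\in\Pi$ and $w_1,\ldots,w_m\in\Pi'$, together with a set $E$ of pairs $(i,j)$ in which every $i$ and every $j$ occurs exactly twice. The quarter circles
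$$\{\cos t\, u_i+\sin t\, w_j \mid 0\leqslant t\leqslant \tfrac\pi 2\},\qquad (i,j)\in E,$$
form a link in $S^3$. To get a diagram of it, mark the points $(\arg u_i,\arg w_j)$ with $(i,j)\in E$ in the plane and join those in the same row or column, with the vertical segments passing over the horizontal ones. Every knot arises in this way, see \cite{Cr, DP}.

If a grid represents a knot $K$, let $\ell_\pm$ be the linking number of $K$ with the copy of $K$ obtained by rotating $\Pi$ by a small angle $\eta$ and $\Pi'$ by $\pm\eta$.

\begin{lemma} \label{grid:lemma}
Every knot is represented by a grid such that $\ell_++\ell_-\neq 0$ and all the $u_i$ and $w_j$ span $k$-rational lines.
\end{lemma}
\begin{proof}
The two rotations translate the diagram by $(\eta,\pm\eta)$. Insert a small step in a horizontal segment, so that it runs right, up, and right again. The knot does not change. There are no new crossings with the translate by $(\eta,-\eta)$, and there are two new crossings of equal sign with the translate by $(\eta,\eta)$. So $\ell_++\ell_-$ changes by $\pm 1$, and we can make it non-zero. The $k$-rational lines are dense in $\Pi$ and $\Pi'$, and a small perturbation completes the proof.
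\end{proof}

We fix such a grid for $K$, identify $K$ with the corresponding polygon in $S^3$, and set
$$e=2(\ell_++\ell_-).$$
Let $C\subset\HH^4$ be the union of the geodesic rays from $o$ with directions in $K$. A \emph{cone} will be the image of $C$ under an isometry of $\HH^4$, with its path metric $d_C$.

There is a $\lambda\geqslant 1$ such that the distance along $K$ is at most $\lambda$ times the distance in $S^3$. It follows that
\begin{equation} \label{cone:eq}
d_C(x,y)\leqslant \lambda\, d(x,y) \qquad \text{for all } x,y\in C.
\end{equation}
Indeed, if $x$ and $y$ are at distances $r$ and $s$ from $o$, then both $d$ and $d_C$ are given by
$$\sinh^2\tfrac d2=\sinh^2\tfrac{r-s}2+\sinh r\sinh s\,\sin^2\tfrac\theta 2 .$$
For $d$ the angle $\theta$ is measured in $S^3$, and for $d_C$ it is measured along $K$ and truncated at $\pi$. The concavity of $\sin$ on $[0,\frac\pi2]$ and the convexity of $\sinh$ on $[0,\infty)$ now give (\ref{cone:eq}).

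\subsection{Surfaces with right-angled corners}
Let $a_i$ generate $\Gamma_{\langle o,u_i\rangle}$ and let $b_j$ generate $\Gamma_{\langle o,w_j\rangle}$. These are pure translations along geodesics through $o$, and we choose them to translate in the directions $u_i$ and $w_j$. For $(i,j)\in E$ both lie in the closed surface group $\Gamma_{ij}=\Gamma_{\langle o,u_i,w_j\rangle}$. This group acts on a plane $P_{ij}\subset\HH^4$, where the two axes cross orthogonally.

\begin{lemma} \label{piece:lemma}
Given $L>0$, the following holds for all large $n$. The surface $P_{ij}/\Gamma_{ij}$ has finite covers $S_{ij}$ of arbitrarily large genus in which the segments $[o,a_i^no]$ and $[o,b_j^no]$ project to simple closed geodesics $\alpha$ and $\beta$ that meet in one point. Moreover, any two disjoint lines in $P_{ij}$ lying above $\alpha\cup\beta$ are at distance greater than $L$.
\end{lemma}
\begin{proof}
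For large $n$, the group $G=\langle a_i^n,b_j^n\rangle$ is a Schottky group and $P_{ij}/G$ is a one-holed torus, where $\alpha$ and $\beta$ are simple and meet once. The $G$-translates of the two axes form a tree $T$ with right angles, whose edge lengths tend to infinity with $n$. A path in $T$ between two disjoint lines is a broken geodesic with right angles that contains a whole edge. Hence its endpoints are at distance greater than $L$ when $n$ is large.

By Scott's theorem \cite{Sc}, for every $L'\geqslant L$ the closed $L'$-neighbourhood of $\alpha\cup\beta$ in $P_{ij}/G$ embeds in an intermediate finite cover $S_{ij}$. The other translates of $T$ under $\pi_1(S_{ij})$ are then at distance greater than $L'$ from $T$. The area of $S_{ij}$, and so its genus, tends to infinity with $L'$.
\end{proof}

We use the same $n$ for all $(i,j)\in E$. Cutting $S_{ij}$ along $\alpha\cup\beta$ gives a compact hyperbolic surface $Q_{ij}$ with one boundary component, made of four geodesic sides that meet at right angles. It comes with a totally geodesic immersion into $M$.

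Two of the sides are copies of $[o,a_i^no]$. Their inward normals are $w_j$ and $-w_j$, and we call them the positive and the negative \emph{$i$-side}. This makes sense because $a_i$ fixes $w_j$. The positive and negative \emph{$j$-sides} are defined likewise. A corner of $Q_{ij}$ has \emph{type} $(\delta,\delta')\in\{\pm1\}^2$ if it is spanned by $\delta u_i$ and $\delta' w_j$, and there is one corner of each type.

Each $i$ occurs in two pairs $(i,j),(i,j')\in E$. We glue the positive $i$-sides of $Q_{ij}$ and $Q_{ij'}$ by the identity of $[o,a_i^no]$, and we glue the negative ones in the same way. We do the same for each $j$. The result is a closed connected surface $\Sigma$ with a map
$$f\colon\Sigma\longrightarrow M.$$
Orient $Q_{ij}$ by $(u_i,w_j)$ if $K$ runs from $u_i$ to $w_j$, and by $(w_j,u_i)$ otherwise. These orientations match along all the sides, so $\Sigma$ is oriented. Its genus $g$ can be made arbitrarily large.

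The gluings preserve the types of the corners. Therefore $\Sigma$ has four vertices, one for each type. The directions tangent to $f$ at the vertex of type $(\delta,\delta')$ form the image of $K$ under
$$\delta\,{\rm id}_\Pi\oplus\delta'\,{\rm id}_{\Pi'}.$$
This map preserves the orientation of $S^3$ for all four choices of signs, since $\Pi$ and $\Pi'$ are planes. As an oriented knot, the link is $K$ if $\delta\delta'=1$ and $K^r$ otherwise.

We give $\Sigma$ its path metric and lift $f$ to the universal covers, getting $\tilde f\colon\tilde\Sigma\to\HH^4$.

\begin{lemma} \label{local:lemma}
If $L\geqslant 5R$, then $\tilde f$ sends every open ball $B(x,R)\subset\tilde\Sigma$ bijectively onto the ball of radius $R$ about $\tilde f(x)$ in some cone, preserving the lengths of paths.
\end{lemma}
\begin{proof}
Consider the lines above $\alpha\cup\beta$ in $P_{ij}$. Given two of them that cross, any third one is disjoint from at least one of the two. So the ball of radius $L$ about a crossing point meets no third line. Hence, for every vertex $v\in\tilde\Sigma$, the ball $B(v,5R)$ is a union of quarter discs and is sent onto the ball about the apex of a cone. This settles the case where $x$ is within $4R$ of a vertex.

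Suppose instead that $x$ is farther from all the vertices, but within $R$ of a point $y$ of an edge. Then $y$ is more than $3R$ away from the vertices. In the two adjacent pieces, every other line is either orthogonal to the line of the edge at a crossing point, or more than $L$ away from it. So $B(y,2R)$ consists of two half discs. It is sent onto a ball in a cone, centred on a singular ray far from the apex.

In the remaining case $B(x,R)$ is a totally geodesic disc, and cones contain such discs.
\end{proof}

\subsection{From local to global}
It remains to choose $R$.

\begin{proof}[Proof of Proposition \ref{main:prop}]
Take $L=5R$. By Lemma \ref{local:lemma} and (\ref{cone:eq}), the map $\tilde f$ is $\lambda$-bilipschitz on every shortest path of length less than $R$. Local quasi-geodesics in $\HH^4$ are quasi-geodesics \cite[Chapitre 3]{CDP}. So there are constants $R_0,\lambda',c$ depending only on $\lambda$ such that, if $R\geqslant R_0$, then
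\begin{equation} \label{qi:eq}
d(x,y)\leqslant \lambda'\, d\big(\tilde f(x),\tilde f(y)\big)+c \qquad\text{for all } x,y\in\tilde\Sigma .
\end{equation}
By the Morse lemma, the closed convex hull of $\tilde f(\tilde\Sigma)$ lies within some distance $D$ of $\tilde f(\tilde\Sigma)$, and $D$ also depends only on $\lambda$. We fix
$$R>\max\{R_0,\ 2\lambda'D+c\}.$$

(a) Two points with the same image are at distance at most $c<R$, so they coincide by Lemma \ref{local:lemma}. Thus $\tilde f$ is an equivariant proper embedding, and a quasi-isometric one. It follows that $f$ is $\pi_1$-injective, that $H=f_*\pi_1(\Sigma)$ is convex cocompact, and that $\Sigma$ embeds in $N=\HH^4/H$. Both $\Sigma$ and $N$ are aspherical, so the inclusion is a homotopy equivalence. From now on we identify $\tilde\Sigma$ with its image.

(b) We already know the links, so we compute $\Sigma\cdot\Sigma$. Let $u_i^\perp\in\Pi$ and $w_j^\perp\in\Pi'$ be the rotations of $u_i$ and $w_j$ by $\frac\pi2$. They are fixed by $\Gamma_{ij}$, so they define parallel normal fields on $Q_{ij}$.

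Remove small balls around the four vertices. On the rest of $Q_{ij}$ choose a function $t$ with values in $[0,\frac\pi2]$ that equals $0$ on the $i$-sides, $\frac\pi2$ on the $j$-sides, and the angle from the $i$-side on the four small arcs. The normal fields
$$\cos t\, u_i^\perp+\sin t\, w_j^\perp$$
match along the edges. The two pieces glued along an $i$-side both lie in the hyperplane orthogonal to $u_i^\perp$, and similarly for the $j$-sides. So a small push along this field makes $\Sigma$ disjoint from itself outside of the balls.

On the link of type $(\delta,\delta')$, the field is the velocity of the rotation with angular speed $\delta$ in $\Pi$ and $\delta'$ in $\Pi'$. This vertex therefore contributes the linking number $\ell_+$ if $\delta\delta'=1$, and $\ell_-$ otherwise. The total is $e$.

(c) We claim that at every $x\in\HH^4\setminus\tilde\Sigma$ there is a direction that makes an acute angle with all the shortest segments from $x$ to $\tilde\Sigma$.

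If $d(x,\tilde\Sigma)>D$, then $x$ is outside of the convex hull, and we take the direction of the nearest point of the hull. Otherwise the points of $\tilde\Sigma$ nearest to $x$ are within $2D$ of each other. By (\ref{qi:eq}) they all lie in one ball $B(y_0,R)\subset\tilde\Sigma$, which is an open subset of a cone with some apex $p$. Let $y\neq p$ be a nearest point. The ray from $p$ through $y$ lies in $\tilde\Sigma$ near $y$, so the triangle $xyp$ has a right angle at $y$ and an acute angle at $x$. Hence $x\neq p$ and the direction of $p$ proves the claim.

In other words, the proper function $d(\cdot,\Sigma)$ has no critical points on $N\setminus\Sigma$ in the sense of Grove and Shiohama \cite{GrS}. A partition of unity gives a smooth vector field on $N\setminus\Sigma$ along which the function decreases, at a rate bounded away from zero on compact sets. We cut the field off near the $\varepsilon$-neighbourhood of $\Sigma$ and near infinity, and its flow is the required isotopy.
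\end{proof}

\begin{remark} \label{cover:rem}
We denote by $X\subset N$ a regular neighbourhood of $\Sigma$, so that
$$X\cong X_{g,e}(J),\qquad J=K\# K\# K^r\# K^r.$$
A subgroup of index $d$ in $H$ gives covers $\Sigma_d\subset X_d\subset N_d$, which still satisfy (a) and (c). The genus of $\Sigma_d$ is $g_d=d(g-1)+1$, and $X_d\cong X_{g_d,de}(\#^dJ)$.

By a theorem of Bergeron, Haglund and Wise \cite{BHW}, the geometrically finite subgroups of $\Gamma$ are separable. Hence every compact subset of $N$ embeds in an intermediate finite cover of $M$, see \cite{Sc}.
\end{remark}

\subsection{Obstructions}
We need two restrictions on the surfaces in a trace. Both are proved by standard methods. The first involves the knot signature $\sigma$.

\begin{lemma} \label{signature:lemma}
Let $e$ be even. If the interior of $X=X_{g,e}(J)$ contains a locally flat surface $S$ whose inclusion is a homotopy equivalence, then $|\sigma(J)|\leqslant 2$.
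\end{lemma}
\begin{proof}
The surface $S$ has a normal disc bundle \cite[Section 9.3]{FQ}, whose boundary $Y$ is a circle bundle with Euler number $e$. Let $V$ be the complement of its interior. By excision $H_*(V,Y)=0$. Since $e$ is even, there is a homomorphism $\chi\colon H_1(V)\to\ZZ_2$ that is non-trivial on the meridian of $S$. It defines a double cover $\hat X\to X$ branched along $S$. The transfer sequence gives $H_*(\hat V,\hat Y;\ZZ_2)=0$ for the preimages of $V$ and $Y$. So $\hat X$ has the rational homology of $S$, and $|\sigma(\hat X)|\leqslant 1$.

Let $S_1\subset X$ be the union of $F\times 0$ and a Seifert surface $\Phi$ for $J$ pushed into $B^4$. The meridian of $J$ bounds a disc that meets $S$ algebraically once, so $\chi$ is non-trivial on it. Therefore $\chi|_{\partial X}$ extends over $B^4\setminus\Phi$ and over $F\times(D^2\setminus 0)$. We get a double cover $\hat X_1\to X$ branched along $S_1$, with the same boundary as $\hat X$.

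The preimage of $B^4$ in $\hat X_1$ has signature $\sigma(J)$ and is bounded by a rational homology sphere \cite{KT}. The rest of $\hat X_1$ is a collar with a genus-$g$ handle attached, which has $b_2=1$. By Novikov additivity $|\sigma(\hat X_1)-\sigma(J)|\leqslant 1$.

The closed manifold $\hat X\cup-\hat X_1$ is a double cover of $X\cup -X$, branched along a locally flat surface with total self-intersection $e-e=0$. The $G$-signature theorem, which holds in this setting \cite[Section 14B]{Wa}, shows that its signature is $2\sigma(X\cup-X)=0$. Hence $\sigma(\hat X)=\sigma(\hat X_1)$.
\end{proof}

The second restriction comes from the adjunction inequality \cite{AM, LM}, see also \cite[Section 11.4]{GS}. It says that a smoothly embedded surface $S$ with $[S]\neq 0$ in a four-dimensional Stein domain satisfies
\begin{equation} \label{adj:eq}
S\cdot S+|\langle c_1,[S]\rangle|\leqslant 2g(S)-2 .
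\end{equation}

\begin{lemma} \label{stein:lemma}
Fix a framed knot in the boundary of a four-dimensional Stein domain $Z$. For all large $g$, the Stein structure extends over a genus-$g$ handle attached along it.

Suppose that $J\subset S^3$ has a Legendrian representative with Thurston--Bennequin number $t$, and that $2g-1+t\geqslant e$. Then every smoothly embedded surface that generates $H_2$ of a connected $d$-fold cover of $X_{g,e}(J)$ has genus at least
$$g_d+\frac{d(t+1)}2 .$$
\end{lemma}
\begin{proof}
A genus-$g$ handle consists of $2g$ one-handles and a two-handle. The latter is attached along the connected sum of the given knot with the attaching circle of the usual diagram for the disc bundles over a surface of genus $g$. That circle has a Legendrian representative with $tb=2g-1$, see \cite{Go} or \cite[Section 11.2]{GS}.

Make the given knot Legendrian. The connected sum raises its contact framing by $2g$. So for large $g$ we can stabilize it some number $s\geqslant 0$ of times until the contact framing exceeds the prescribed one by exactly one. The Stein structure then extends by Eliashberg's theorem \cite{Go}.

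For $X_{g,e}(J)$ we have $s=2g-1+t-e$. The value of $c_1$ on the generator of $H_2$ is the rotation number of the attaching circle. By choosing all the stabilizations with the same suitable sign, we make it at least $s$ in absolute value. A $d$-fold cover is again Stein, and there both the self-intersection and the value of $c_1$ on the generator are multiplied by $d$. Now (\ref{adj:eq}) gives
$$2g(S)-2\geqslant d(e+s)=2g_d-2+d(t+1),$$
as required.
\end{proof}

\subsection{Proofs of the theorems}
Let $K_1$ be the right-handed trefoil, and $K_2$ its untwisted positive Whitehead double. We have $|\sigma(K_1)|=2$. The knot $K_2$ has trivial Alexander polynomial, so it bounds a locally flat disc in $B^4$ \cite[Section 11.7]{FQ}. It also has a Legendrian representative with $tb=1$, see \cite{Ru, AM}.

For $h=1,2$ we apply Proposition \ref{main:prop} to $K_h$ and call $f_h$ the composition $\Sigma\hookrightarrow N\to M$. When $h=2$ the knot $J$ has a Legendrian representative with $tb=7$, and we take $g$ with $2g+6\geqslant e$.

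\begin{proof}[Proof of Theorem \ref{embed:thm}]
Suppose that an elevation of degree $d$ of $f_h$ is homotopic to an embedding. The embedding lifts to the corresponding cover $N_d$, where it is homotopic to the inclusion of $\Sigma_d$. By (c) we can move it into the interior of $X_d$.

For $h=1$ we have $|\sigma(\#^dJ)|=8d$, so the embedding is not locally flat by Lemma \ref{signature:lemma}. For $h=2$ it is not smooth, because Lemma \ref{stein:lemma} would give $g_d\geqslant g_d+4d$.

On the other hand, for $h=2$ we can replace the four small cones at the vertices of $\Sigma$ with locally flat discs. This gives a locally flat surface in $X$ homotopic to $\Sigma$, and $X$ embeds in a finite cover of $M$ by Remark \ref{cover:rem}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{genus:thm}]
Fix $h\in\{1,2\}$. Let $r\in(0,1)$ be smaller than the injectivity radius of $M$, and set $T=3+8\pi g/r$. Choose an orientable finite cover $M'$ in which the closed $(T+2)$-neighbourhood $U$ of $\Sigma\subset N$ embeds. Let $\alpha_h=[\Sigma]\in H_2(M';\ZZ)$, so that $\alpha_h\cdot\alpha_h=e\neq0$.

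We claim that, if a map $\psi\colon S\to M'$ represents $\alpha_h$ and $g(S)\leqslant g$, then $g(S)=g$ and $\psi$ lifts to a homotopy equivalence $S\to N$.

The surface $S$ is not a sphere, since $M'$ is aspherical. By straightening a one-vertex triangulation and approximating, we homotope $\psi$ to a smooth map of area less than $4\pi g$. Let $\varphi\colon M'\to\RR$ be a smooth 2-Lipschitz function within $\frac12$ of $d(\cdot,\Sigma)$. By the coarea formula, $\varphi\circ\psi$ has a regular value $t\in[2,T]$ whose level curves have images of total length less than $r$. Each of these loops bounds a singular disc in $U\setminus\Sigma$.

Cut $S$ along the level curves and cap off with these discs. We get some closed surfaces whose classes add up to $\alpha_h$. Those coming from $\{\varphi\circ\psi\geqslant t\}$ miss $\Sigma$, and the others lie in $U\subset N$. As $\alpha_h\cdot\Sigma\neq0$, one of the latter has non-zero degree over $\Sigma\simeq N$, and so its genus is at least $g$.

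It follows that $g(S)=g$, and that the corresponding subsurface of $S$ is the complement of some discs. This subsurface carries $\pi_1(S)$, so $\psi$ lifts to $N$. The lift has degree one over $\Sigma$ because $\alpha_h$ has infinite order. A map of degree one between surfaces of the same genus is a homotopy equivalence, and the claim is proved.

In particular $g_{\rm sing}(\alpha_h)=g$, and an embedded surface of genus $g$ that represents $\alpha_h$ lifts to an embedding in $N$ that is a homotopy equivalence. By the previous proof, such an embedding cannot be locally flat if $h=1$, and cannot be smooth if $h=2$. For $h=2$ we have constructed a locally flat one close to $\Sigma$.
\end{proof}

For the last theorem we use the following result of Hayden \cite[Sections 2 and 3]{Ha}. Its first part rests on work of Conway and Powell \cite{CP}.

\begin{theorem}[Hayden] \label{hayden:thm}
There is a knot $K_3$ bounding smooth discs $\Delta,\Delta'\subset B^4$ that are isotopic through homeomorphisms of $B^4$ fixing $S^3$. The double branched covers $W$ and $W'$ of the discs are contractible, and their common boundary contains a framed knot $\gamma$ along which we attach a two-handle, getting $W_\gamma$ and $W'_\gamma$, so that:
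\begin{enumerate}
\item $W_\gamma$ is a Stein domain, and the generator $x$ of $H_2(W_\gamma)$ has $x\cdot x=-2$ and $\langle c_1,x\rangle\neq0$;
\item the generator of $H_2(W'_\gamma)$ is represented by a smoothly embedded sphere.
\end{enumerate}
\end{theorem}

In \cite{Ha} the manifolds $W_\gamma$ and $W'_\gamma$ appear as the double branched covers of two annuli, obtained by adding the same band to the two discs. The band lifts to the two-handle. We push $\gamma$ off the branch knot once and for all.

\begin{proof}[Proof of Theorem \ref{exotic:thm}]
We apply Proposition \ref{main:prop} to $K_3$, with $g$ to be chosen below. Take $\varepsilon$ so that the closed $2\varepsilon$-neighbourhood of $\Sigma$ lies in the interior of $X$. Working in the $\varepsilon$-neighbourhood, we round the edges of $\Sigma$ and replace the four cones with copies of $\Delta$ to get a smooth surface $S$. Using $\Delta'$ instead we get $S'$. These surfaces are homotopic to $\Sigma$, and they are related by a topological isotopy supported in four balls. Let $M'$ be a finite cover of $M$ in which $X$ embeds.

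Since $e$ is even, $X$ has a double cover $\hat X$ branched along $S$, given by $(p,z)\mapsto(p,z^2)$ on $F\times D^2$. It consists of the boundary sum $\natural^4W$ and a genus-$g$ handle, attached along the branch knot with framing $e/2$. Adding two-handles along the four copies of $\gamma$ gives a manifold $Z$. We define $\hat X'$ and $Z'$ from $S'$ in the same way.

The manifold $Z$ is obtained from the Stein domain $\natural^4W_\gamma$ by attaching a genus-$g$ handle along a framed knot that does not depend on $g$. By Lemma \ref{stein:lemma} we can choose $g$ so that the Stein structure extends to $Z$.

Let $M''\to M'$ be a finite cover, possibly trivial. A component of the preimage of $X$ is some $X_d$, and it contains the preimages $S_d$ and $S_d'$ of $S$ and $S'$. Suppose that $S_d'$ is smoothly isotopic to $S_d$ in $M''$.

The isotopy lifts to $N_d$, where it starts at $S_d'$ and ends at some component of the preimage of $S_d$. This component is homologous to $\pm\Sigma_d$. Since $de\neq0$ it meets $S_d\subset X_d$, and hence equals it. By (c) we can move the whole isotopy into the interior of $X_d$ without changing its two ends. Extending it, we get a diffeomorphism of $X_d$ that carries $S_d'$ to $S_d$ and is isotopic to the identity relative to the boundary.

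Let $\hat X_d$, $Z_d$ and $\hat X_d'$, $Z_d'$ be the $d$-fold covers induced by $X_d\to X$. The exterior of $S_d$ in $X_d$ is a homology cobordism, as in Lemma \ref{signature:lemma}, so its double covers are determined by their restrictions to $\partial X_d$. The diffeomorphism therefore lifts to one $\hat X'_d\to\hat X_d$ that is the identity on the boundary, and then extends to
$$\Psi\colon Z_d'\longrightarrow Z_d .$$

Pick one of the $4d$ two-handles. It lies in a copy of $W'_\gamma$ in $Z_d'$ and in a copy of $W_\gamma$ in $Z_d$. Let $x'$ and $x$ be the generators of $H_2$ of these copies, oriented by the core of the handle. We show that $\Psi_*(x')=x$ in rational homology.

The group $H_2(\hat X_d;\QQ)$ is generated by the branch surface, which has self-intersection $de/2\neq0$. So a class in $H_2(Z_d;\QQ)$ is determined by its intersection numbers with the branch surface and with the cocores of the two-handles. The map $\Psi$ preserves these numbers. They are the same for $x'$ and $x$: the first is the linking number of $\gamma$ with the branch knot in $\partial W=\partial W'$, and the others are $1$ for the chosen handle and $0$ for the rest.

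Thus $\Psi$ sends the sphere of Theorem \ref{hayden:thm} to a smooth sphere in the Stein domain $Z_d$ that has self-intersection $-2$ and on which $c_1$ does not vanish. This contradicts (\ref{adj:eq}).
\end{proof}

\section{Comments} \label{comments:sec}

A surface that does not virtually embed might still come close to doing so, and this suggests a weaker form of Question \ref{main:q}.

\begin{question}
Does every $\pi_1$-injective surface in a closed hyperbolic four-manifold have elevations of degrees $d\to\infty$ that are homotopic to generic smooth immersions with $o(d)$ double points?
\end{question}

The answer is again no, even for a surface that virtually embeds locally flatly.

\begin{corollary}
A generic smooth immersion homotopic to an elevation of degree $d$ of $f_2$ has at least $4d$ double points.
\end{corollary}
\begin{proof}
Lift the immersion to $N_d$. This does not increase the number of double points. Resolving a double point adds one to the genus and preserves the homology class. We resolve them all, move the result into $X_d$, and apply Lemma \ref{stein:lemma} with $t=7$.
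\end{proof}

It is essential in Theorem \ref{embed:thm} that the four vertices have the same handedness. In a surface built by reflections the knotted vertices come in mirror pairs, whose signatures cancel. Splitting $T_o\HH^4$ into two planes avoids this, because every change of signs in the construction is then a rotation.

Other differences between the smooth and topological categories have been found recently in closed aspherical four-manifolds. These include exotic smooth structures \cite{DHHRS} and exotic diffeomorphisms \cite{KLMM}. The former are also detected by applying the adjunction inequality in an infinite cover. Our theorems concern surfaces in the standard smooth structure of a hyperbolic manifold, and they do not produce an exotic one.

We used arithmeticity to find the totally geodesic surfaces $P_{ij}/\Gamma_{ij}$ and to separate $H$. The obstructions of Theorem \ref{embed:thm} do not need separability, so the following is natural.

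\begin{question}
Does every closed hyperbolic four-manifold contain a $\pi_1$-injective surface that does not virtually embed?
\end{question}

The proof of Theorem \ref{genus:thm} shows only that $g_{\rm diff}(\alpha_2)-g_{\rm top}(\alpha_2)\geqslant 1$, because a surface of genus greater than $g$ need not lift to $N$. We do not know whether this difference can be arbitrarily large in closed hyperbolic four-manifolds.

\end{document}
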